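\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\h}{\mathcal{H}^n}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\ps}{P^*_{\rm wet}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\step}[1]{\medskip\noindent{\it Step #1}:}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\numberwithin{figure}{section}

\title{The wet double bubble theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

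\begin{document}

\begin{abstract}
We determine the shape of two air bubbles coated by liquid in $\R^{n+1}$, $n\ge2$, for all air volumes and every prescribed liquid pressure. Below a critical pressure, every minimizer consists of three collapsed spherical films and one ring-shaped Plateau border bounded by three Delaunay hypersurfaces. Above it, the minimizer consists of three round spheres. This solves the problem with prescribed liquid volume wherever the minimal energy agrees with its convex envelope. In particular it solves it for all small liquid volumes, where the minimizer is also unique. The main step is an instability theorem for toroidal bubbles that uses only rotation numbers.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
The least-area way to enclose two volumes is by three spherical caps meeting at $120^\circ$. This is the double bubble theorem, proved by Hutchings, Morgan, Ritor\'e and Ros in $\R^3$ \cite{HMRR} and by Reichardt in higher dimensions \cite{Rei}. Other proofs are in \cite{Law,MN}, and proofs of Sullivan's conjecture for more bubbles have recently appeared in \cite{Wang,Sul}. All of these results concern dry foams. In a real foam the liquid has volume, and it gathers in channels, called Plateau borders, where the films meet \cite{WH}. We ask what becomes of the double bubble once this liquid is taken into account.

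We use the model of Wellington \cite{Wel}, which adapts to clusters the capillarity theory of soap films of \cite{KMS}. A {\bf cluster} $\E$ is a partition of $\R^{n+1}$ into four sets of finite perimeter: two bubbles $E_1,E_2$ and a liquid chamber $L$, all of finite volume, and the exterior $E_0$. We call $E_0,E_1,E_2$ the {\bf air chambers}. The {\bf relaxed wet perimeter} is
\[
\ps(\E)=P(E_0)+P(E_1)+P(E_2).
\]
An interface between air and liquid is counted once. An interface between two air chambers, called a {\bf collapsed film}, is counted twice. For $\e\ge0$ set
\begin{equation}\label{volume problem}
\varphi_\e=\varphi_\e(v_1,v_2)=\inf\big\{\ps(\E):|E_1|=v_1,\ |E_2|=v_2,\ |L|=\e\big\}.
\end{equation}
It is shown in \cite{Wel} that minimizers exist and are regular, and that for $\e>0$ the infimum is unchanged if collapsed films are forbidden. Whether that restricted infimum is attained is left open there.

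Less is known about the shape of minimizers. Planar problems of this kind are studied in \cite{BM,Nov}, and the location of the Plateau borders of a soap film as the liquid volume vanishes is determined in \cite{MNR}. We know of no earlier description of a minimizing wet cluster with a collapsed film in dimension three or more. The proofs of the dry theorem do not carry over directly. Those of \cite{HMRR,Rei} use the $120^\circ$ angles and the geometry of Delaunay curves joining two common endpoints. That of \cite{MN} shows that all interfaces are spherical, which is false here.

It is natural to prescribe the pressure $\lambda$ of the liquid, measured relative to the exterior, instead of its volume. Let $r_i$ be the radius of a ball of volume $v_i$, and put
\[
r=r_1+r_2,\qquad \e_c=|B_r|-v_1-v_2.
\]
If $\e\ge\e_c$, the isoperimetric inequality shows that the minimizers of \eqref{volume problem} are two disjoint balls inside a third. For $\e=\e_c$ the three balls are mutually tangent, and we call this cluster the {\bf round cluster}. Only the range $\e\le\e_c$ is in question, so we consider
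\begin{equation}\label{pressure problem}
\inf\big\{\ps(\E)-\lambda|L|:\ |E_1|=v_1,\ |E_2|=v_2,\ |L|\le\e_c\big\}.
\end{equation}
For $\lambda\le0$ the bound on $|L|$ can be dropped. For $\lambda>0$ some bound is needed to keep the infimum finite.

\subsection{Main results}
Throughout, $n\ge2$. Given an axis in $\R^{n+1}$, we write $z$ for the coordinate along it and $\rho$ for the distance from it. The outer unit normal of $E_i$ is $\nu_i$.

\begin{definition}\label{standard}
A {\bf standard wet double bubble} is a cluster which is invariant under the rotations about an axis and has the following properties.

\smallskip\noindent{\bf (i):} Each $\pa E_i$ is a $C^{1,1}$ hypersurface homeomorphic to a sphere. Any two of them meet in a spherical cap or flat disk of positive area.

\smallskip\noindent{\bf (ii):} $L$ is a ring whose meridian section is a curvilinear triangle with three cusps and with one side on each $\pa E_i$.

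\smallskip\noindent{\bf (iii):} There are $k_0,k_1,k_2\in\R$ and $F>0$ such that
\begin{equation}\label{standard equations}
\nu_i\cdot\nabla\rho=k_i\rho-F\rho^{1-n}\ \text{ on }\pa E_i\cap\pa L,\qquad
\nu_i\cdot\nabla\rho=\frac{k_i-k_j}{2}\,\rho\ \text{ on }\pa E_i\cap\pa E_j.
\end{equation}
The number $-nk_0$ is its {\bf liquid pressure}.
\end{definition}

The sides of the Plateau border are thus Delaunay hypersurfaces with mean curvatures $nk_i$ and a common flux $F$. The film between $E_i$ and $E_j$ ends at distance $(2F/(k_i+k_j))^{1/n}$ from the axis. The whole cluster is obtained from \eqref{standard equations} by quadrature.

\begin{theorem}\label{main}
For all $v_1,v_2>0$ and $\lambda\in\R$, problem \eqref{pressure problem} has minimizers. There is $\lambda_c>n/(r_1+r_2)$, depending on $n,v_1,v_2$, such that the following hold.

\smallskip\noindent{\bf (i):} If $\lambda<\lambda_c$, every minimizer is a standard wet double bubble with liquid pressure $\lambda$.

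\smallskip\noindent{\bf (ii):} If $\lambda>\lambda_c$, the round cluster is the only minimizer, up to isometries.

\smallskip\noindent{\bf (iii):} If $\lambda=\lambda_c$, minimizers of both kinds exist, and there are no others.
\end{theorem}

For prescribed liquid volume we obtain the following.

\begin{theorem}\label{volume}
Let $v_1,v_2>0$.

\smallskip\noindent{\bf (i):} Suppose $\e\in(0,\e_c)$ is a point at which $\varphi_\e$ agrees with its convex envelope on $[0,\e_c]$. Then every minimizer of \eqref{volume problem} is a standard wet double bubble. In particular, the infimum is not attained by a cluster without collapsed films.

\smallskip\noindent{\bf (ii):} There is $\e_0>0$ such that every $\e\in(0,\e_0)$ is such a point. For these $\e$ the minimizer is unique up to isometries.
\end{theorem}

These results stop short of solving \eqref{volume problem} for every $\e$. We do not treat the volumes at which $\varphi_\e$ lies above its convex envelope, and these include an interval just below $\e_c$. We also prove uniqueness of the parameters $k_i,F$ only for small $\e$.

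The proof has three parts. In Section \ref{sec:reflection} we reduce to rotationally symmetric minimizers by the reflection method of \cite{Hut}, modified to respect the bound on $|L|$. The exclusion of empty chambers and the final reassembly of reflected halves also follow ideas of \cite{Hut}.

In Section \ref{sec:networks} we rule out toroidal bubbles; this is the main new step. From \cite{HMRR} we take the idea of cutting a rotation Jacobi field along its zeros, and from \cite{Rei} the induction from the leaves of a tree of bubbles. As in \cite{MN}, we use odd variations, which preserve volumes automatically. The difference is that we do not look for an unstable direction of the original cluster. We show instead that a toroidal leaf can be replaced by a single artificial film without losing stability or changing any rotation number. This is a form of Kron reduction of electrical networks \cite{DB}. It uses neither the angles at junctions nor the shape of Delaunay curves.

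Sections \ref{sec:symmetric} and \ref{sec:proof} complete the classification, and Section \ref{sec:dry} treats small liquid volumes.

\section{Reflection competitors}\label{sec:reflection}

\subsection{Preliminary results}
We use the following results from \cite[Theorems 1.1--1.4 and Sections 4--5]{Wel}. Mean curvature is the sum of the principal curvatures, and is positive for a ball with its outer normal. For $(\Lambda,r_0)$-perimeter minimizers and volume-fixing variations we refer to \cite{Mag}.

\begin{theorem}[\cite{Wel}]\label{known}
For $\e>0$ the infimum \eqref{volume problem} is attained, and $\varphi_\e\to\varphi_0$ as $\e\to0$. In a minimizer, $E_1,E_2,L$ are bounded and each air chamber is a $(\Lambda,r_0)$-perimeter minimizer. There are constants $\lambda_0=0,\lambda_1,\lambda_2,\lambda_L$ such that, with respect to $\nu_i$, the mean curvature is $\lambda_i-\lambda_L$ on the interface of $E_i$ with $L$, and $(\lambda_i-\lambda_j)/2$ on its interface with $E_j$. Near a point of the reduced boundary of a chamber, one of the following holds.

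\smallskip\noindent{\bf (a):} There is a single smooth interface.

\smallskip\noindent{\bf (b):} Two air chambers $E_i,E_j$ are bounded by ordered $C^{1,1}$ graphs which touch at the point. The region between the graphs is $L$, and it accumulates at the point. In this case
\begin{equation}\label{pressure inequality}
\lambda_i+\lambda_j>2\lambda_L.
\end{equation}
\end{theorem}

Shrinking a cluster slightly and adding small distant balls to its chambers shows that $\varphi_\e(v_1,v_2)$ is continuous in $(v_1,v_2,\e)\in(0,\infty)^3$. Hence $\e\mapsto\varphi_\e$ is continuous on $[0,\e_c]$. Let $\I_\lambda$ be the set of minimum points of $\varphi_\e-\lambda\e$ on this interval. The minimizers of \eqref{pressure problem} are the minimizers of \eqref{volume problem} with $\e\in\I_\lambda$. Define
\[
\lambda_c=\sup_{0\le\e<\e_c}\frac{\varphi_{\e_c}-\varphi_\e}{\e_c-\e}.
\]

\begin{lemma}\label{contact set}
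We have $n/r<\lambda_c<\infty$, and $\e_c\in\I_\lambda$ if and only if $\lambda\ge\lambda_c$. If $\lambda>\lambda_c$, then $\I_\lambda=\{\e_c\}$. If $\lambda\le\lambda_c$, then $\I_\lambda\setminus\{\e_c\}$ is a nonempty compact subset of $(0,\e_c)$.
\end{lemma}

\begin{proof}
Scale so that $r=1$. The isoperimetric inequality bounds $\varphi_\e$ below by the sum of the perimeters of three balls of volumes $v_1$, $v_2$ and $v_1+v_2+\e$. Equality holds at $\e_c$, where this sum has derivative $n$. So the quotient defining $\lambda_c$ has upper limit at most $n$ as $\e\to\e_c$.

The dry double bubble has less area than two separate spheres. The quotient at $\e=0$ therefore exceeds
\[
\frac{(n+1)(1-r_1^n-r_2^n)}{1-r_1^{n+1}-r_2^{n+1}}\ge n.
\]
The last inequality says that $b_n(r_1)+b_n(r_2)\le1$, where $b_n(s)=s^n(1+n(1-s))$. It holds because $b_n$ is nonincreasing in $n$ and $b_2(s)+b_2(1-s)=1$. Thus $\lambda_c$ is finite, exceeds $n$, and is attained, and the quotient is smaller than $\lambda_c$ near $\e_c$.

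This gives every assertion except $0\notin\I_\lambda$. By \cite{HMRR,Rei}, $\varphi_0$ is attained by the dry double bubble. In its meridian section, cut off the three $120^\circ$ corners at distance $s$ from the junction, and fill the resulting triangle with liquid. This lowers $\ps$ by at least $cs$, for some $c>0$, and changes the volumes by $O(s^2)$. Restoring $v_1,v_2$ costs $O(s^2)$, so $0\notin\I_\lambda$.
\end{proof}

For $\lambda\le\lambda_c$, let $\M_\lambda$ be the nonempty set of minimizers of \eqref{pressure problem} with $|L|<\e_c$.

\subsection{Reflections}
Given a hyperplane $M$, let $\E^\pm$ be the two clusters obtained by keeping the part of $\E$ on one side of $M$ and reflecting it. Their average volumes are those of $\E$, and
\begin{equation}\label{doubling}
\ps(\E^+)+\ps(\E^-)=2\ps(\E)-2\sum_{i=0}^2\h(M\cap\pa^*E_i).
\end{equation}

\begin{lemma}\label{bisection}
Let $\E\in\M_\lambda$ and let $V\subset\R^{n+1}$ be a two-dimensional subspace. There is a hyperplane $M$ with normal in $V$ such that $\E^\pm\in\M_\lambda$ and $\h(M\cap\pa^*E_i)=0$ for $i=0,1,2$.
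\end{lemma}

\begin{proof}
Let $\e=|L|$ and $\e^+=\max(\I_\lambda\setminus\{\e_c\})$. Choose a unit vector $e\perp V$. For $(\xi,c)$ in the unit sphere of $(V\oplus\R e)\times\R$, let $b_1,b_2,b_3$ be the volumes of $E_1,E_2,L$ in $\{x\cdot\xi>c\}$ minus their volumes in $\{x\cdot\xi<c\}$. These are continuous odd functions on a three-dimensional sphere.

Suppose that $b_1=b_2=0$ and $\e+|b_3|\le\e_c$. The clusters $\E^\pm$ have liquid volumes $\e\pm b_3$, so both are admissible. By \eqref{doubling} both are minimizers, and the sum in \eqref{doubling} vanishes. In particular $\e+|b_3|\notin(\e^+,\e_c)$ whenever $b_1=b_2=0$.

Let $\chi$ be a continuous function of $\e+|b_3|$ which equals $1$ up to $\e^+$ and $0$ from $\e_c$ on. By the Borsuk--Ulam theorem, the odd map
\[
\big(b_1,\ b_2,\ \chi\,\xi\cdot e+(1-\chi)\,b_3\big)
\]
has a zero, at which $\xi\ne0$ because $b_1=0$. If $\e+|b_3|\ge\e_c$ there, the last component would be $b_3\ne0$. Hence $\e+|b_3|\le\e^+$, so $\chi=1$ and $\xi\in V$.
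\end{proof}

\begin{lemma}\label{symmetry}
If $\E\in\M_\lambda$ is symmetric about $n$ mutually orthogonal hyperplanes, then it is invariant under the rotations about their common line $\ell$. In particular, $\M_\lambda$ contains a rotationally symmetric cluster.
\end{lemma}

\begin{proof}
The product of the $n$ reflections exchanges the two sides of every hyperplane $M\supset\ell$. Thus $M$ bisects $E_1,E_2,L$. By \eqref{doubling}, both $\E^\pm$ are minimizers and $\h(M\cap\pa^*E_i)=0$.

Let $x\in M\cap\pa^*E_i$. If $\nu_i(x)$ were oblique to $M$, the blow-up of $E_i^+$ at $x$ would be a wedge, which does not minimize perimeter. If $\nu_i(x)$ were normal to $M$, the sets $E_i^\pm$ would have densities $0$ and $1$ at $x$. By the density estimates, $E_i$ would then be a half-space bounded by $M$ near $x$, which has been excluded. So $\nu_i(x)$ is tangent to every hyperplane containing $\ell$ and $x$. The infinitesimal rotations about $\ell$ therefore annihilate the indicator function of $E_i$, and $E_i$ is invariant.

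For the last assertion, apply Lemma \ref{bisection} $n$ times, choosing $V$ orthogonal to the normals already used.
\end{proof}

\section{Stable networks}\label{sec:networks}
This section is independent of the rest of the paper. In the application, the graph will be the meridian section of a minimizer, and $Q$ will be its second variation in the first angular mode.

\subsection{Networks}
A {\bf network} is a finite metric graph $G$ with a continuous map $\alpha:G\to\R/\pi\Z$ which is affine on each edge, and whose outgoing slopes sum to zero at each vertex. The {\bf rotation} along a path is the increment of a continuous real lift of $\alpha$.

A {\bf test function} assigns to each point $x$ and each lift $a$ of $\alpha(x)$ a number $\psi(x,a)=-\psi(x,a+\pi)$. It is required to be Lipschitz along paths on which the lift is chosen continuously. The network is {\bf stable} if
\[
Q(\psi)=\int_G\dot\psi^2-\dot\alpha^2\psi^2\ge0
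\]
for all test functions. We call the test functions $b\sin(\alpha-c)$, with $b,c\in\R$, {\bf waves}. A wave solves $\ddot\psi+\dot\alpha^2\psi=0$ on edges, and its outgoing derivatives sum to zero at every point. In a stable network, every $\psi$ with $Q(\psi)=0$ has these two properties.

\begin{lemma}\label{operations}
Let $G$ be a stable network.

\smallskip\noindent{\bf (i):} A component $W$ of $\{\alpha\not\equiv c\}$ cannot approach one of its boundary points along exactly one direction. In particular, the rotation along an edge has absolute value at most $\pi$, and less than $\pi$ if its endpoints are distinct.

\smallskip\noindent{\bf (ii):} Identifying two points with the same value of $\alpha$ gives a stable network. So does merging two edges with the same endpoints and the same rotation into one edge, whose slope is the sum of the two slopes.

\smallskip\noindent{\bf (iii):} If $G$ is the union of two subgraphs meeting in a single point, then each of them is a stable network. In particular, an edge that disconnects $G$ has slope zero.
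\end{lemma}

\begin{proof}
For (i), let $\psi$ equal $\sin(\alpha-c)$ on $W$ and $0$ elsewhere. Integration by parts gives $Q(\psi)=0$. At a boundary point as described, $\psi$ would have exactly one nonzero outgoing derivative, which is impossible.

Both operations in (ii) amount to restricting $Q$ to a subspace. When merging edges of lengths $l_1,l_2$, we give the new edge the length $(l_1^{-1}+l_2^{-1})^{-1}$ and use functions that agree at proportional points.

For (iii), let $q$ be the common point. Summing the vertex conditions over one subgraph shows that its own outgoing slopes at $q$ sum to zero. A test function on one subgraph extends to the other as a multiple of $\cos(\alpha-\alpha(q))$, and the extension contributes nothing to $Q$.
\end{proof}

\subsection{Removing a cycle}
A {\bf gate} of a cycle $\Gamma\subset G$ is either a point of $\Gamma$, or a point off $\Gamma$ joined to two distinct points of $\Gamma$ by two edges, its {\bf legs}.

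\begin{figure}[h]
\begin{tikzpicture}[scale=.9]
\coordinate (p) at (-3.4,0); \coordinate (pp) at (3.4,0);
\coordinate (x) at (-1.6,.8); \coordinate (xx) at (1.6,.8);
\coordinate (y) at (-1.6,-.8); \coordinate (yy) at (1.6,-.8);
\draw (x)--(p)--(y) (xx)--(pp)--(yy);
\draw[very thick] (y)--(x)--(xx)--(yy)--cycle;
\node[left] at (p) {$p$}; \node[right] at (pp) {$p'$};
\node[above] at (x) {$x$}; \node[above] at (xx) {$x'$};
\node[below] at (y) {$y$}; \node[below] at (yy) {$y'$};
\node at (0,0) {$2\pi$}; \node at (-2.15,0) {$-\pi$}; \node at (2.15,0) {$-\pi$};
\end{tikzpicture}
\caption{The cycle $\Gamma$ (bold) and its gates, with the counterclockwise rotation around each face.}\label{fig}
\end{figure}

\begin{lemma}\label{removal}
Let $\Gamma$ be a cycle with rotation $\pm2\pi$ in a stable network. Suppose it has two gates $p,p'$ such that the union $U$ of $\Gamma$ and the legs meets the rest of the network only in $\{p,p'\}$.

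\smallskip\noindent{\bf (i):} Neither gate lies on $\Gamma$, and $\alpha(p)\ne\alpha(p')$.

\smallskip\noindent{\bf (ii):} Suppose $U$ is as in Figure \ref{fig}, where the edges $xx'$ and $yy'$ are allowed to be points. That is, the rotation is $-2\pi$ along $yxx'y'y$, and $-\pi$ along each of $pyxp$ and $p'x'y'p'$. Then the paths $pxx'p'$ and $pyy'p'$ have the same rotation. Moreover, $U$ can be replaced by a single edge from $p$ to $p'$, with this rotation and with nonzero slope, so that the result is a stable network.
\end{lemma}

\begin{proof}
\step{one} We prove (i). Let $N=\{\alpha=\alpha(p')\}$. Since $\Gamma$ has rotation $\pm2\pi$, the set $\Gamma\setminus N$ has at least two components. Each is an open arc with distinct endpoints. If the component of $G\setminus N$ containing such an arc missed $p$, it would consist of that arc and pieces of legs attached to it. This contradicts Lemma \ref{operations}(i) at an endpoint of the arc.

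So every component of $\Gamma\setminus N$ is joined to $p$ within $U\setminus N$. This forces $p\notin\Gamma\cup N$. It also shows that $\Gamma\setminus N$ has exactly two components, one containing the foot of each leg of $p$, and that these legs avoid $N$. The same holds with $p$ and $p'$ exchanged.

\step{two} We locate the values of $\alpha$ in case (ii). Lift $\alpha$ along the two paths, starting from the same value $a$ at $p$, and write $a_x,a_{x'},a_y,a_{y'}$ for the values obtained. The hypotheses say that both lifts end at the same value $a'$, and that along $yxx'y'y$ there is a lift taking successively the values
\begin{equation}\label{lifts}
a_y+\pi,\quad a_x,\quad a_{x'},\quad a_{y'}-\pi,\quad a_y-\pi.
\end{equation}
The edges $yx$ and $x'y'$ have rotation less than $\pi$ in absolute value, so
\begin{equation}\label{crossing}
a_y<a_x,\qquad a_{x'}<a_{y'}.
\end{equation}

By step one, $a,a_x,a_y$ lie in one component $S'$ of $\R\setminus(a'+\pi\Z)$. Moreover $\Gamma\setminus N$ has only two components. So from $x$ to the final visit to $y$, the lift \eqref{lifts} takes values only in $S'$, in $S'-\pi$, and at their common endpoint. Therefore
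\[
a_{x'}<\sup S',\qquad a_{y'}>\inf S'.
\]
Symmetrically, $a',a_{x'},a_{y'}$ lie in one component $S$ of $\R\setminus(a+\pi\Z)$, and
\[
a_x>\inf S,\qquad a_y<\sup S.
\]

The interval $[a_{x'},a_{y'}]\subset S$ thus meets $S'$. Since $a\in S'$, the interval $S$ is either $(a-\pi,a)$ or $(a,a+\pi)$. Hence $0<|a'-a|<\pi$. If $a<a'$, then $S=(a,a+\pi)$ and $S'=(a'-\pi,a')$, and the inequalities above give $a_x,a_{x'}\in(a,a')$. If $a'<a$, they give $a_y,a_{y'}\in(a',a)$.

By \eqref{crossing} there are points $x_*\in xx'$ and $y_*\in yy'$ at which the two lifts take a common value $c$. In both cases $c$ lies strictly between $a$ and $a'$.

\step{three} We find the sign of the slope. The points $x_*,y_*$ divide $U$ into a left part $U_0\ni p$ and a right part containing $p'$. Let $\sigma_x$ and $\sigma_y$ be the total slopes passing from left to right through $x_*$ and $y_*$. By the vertex conditions, $\sigma=\sigma_x+\sigma_y$ is also the total slope leaving $p$ along its legs, and the total slope entering $p'$ along its legs.

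The function
\[
\psi=\sin(\alpha-c)\,1_{U_0}-\frac{\sin(a-c)}{\sin(a-a')}\,\sin(\alpha-a')\,1_U
\]
is continuous at $x_*,y_*$ and vanishes at $p,p'$. So it is a test function. It is a wave on each part of $U$, and integration by parts leaves only the terms at $x_*$ and $y_*$:
\[
0\le Q(\psi)=\sigma\,\frac{\sin(c-a)\sin(a'-c)}{\sin(a'-a)}.
\]
By step two, $\sigma(a'-a)\ge0$. If $\sigma=0$, then $Q(\psi)=0$, and the vertex condition for $\psi$ at $x_*,y_*$ gives $\sigma_x=\sigma_y=0$. Then $a_x=c=a_y$, contradicting \eqref{crossing}. Hence $\sigma(a'-a)>0$.

\step{four} Replace $U$ by an edge of length $(a'-a)/\sigma$ on which the lift runs from $a$ to $a'$. Its slope is $\sigma$, so the result is a network. Consider a test function on it. Since $0<|a'-a|<\pi$, there is a wave with the same values at $p$ and $p'$. By Wirtinger's inequality, substituting this wave on the new edge does not increase $Q$. A wave $b\sin(\alpha-c')$ has the same energy on the new edge as on $U$, namely
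\[
\sigma b^2\big[\sin(s-c')\cos(s-c')\big]_{s=a}^{s=a'}.
\]
Stability of the new network therefore follows from that of $G$.
\end{proof}

\subsection{Diagrams}
Let $\HH=\{(z,\rho):\rho>0\}$, and call $\pa\HH$ the axis. A {\bf diagram} consists of a closed topological disk $D\subset\overline\HH$ meeting the axis in a segment, and finitely many closed topological disks in $D$ with disjoint interiors, called {\bf cells}. Each cell either meets the axis in a segment or misses it. In the second case it is a {\bf ring}.

The parts in $\HH$ of the boundaries of $D$ and of the cells are the {\bf sheets}, and that of $D$ is the {\bf outer sheet}. The components of the interior of $D$ minus the cells are the {\bf liquid faces}. A liquid face is {\bf free} if its closure misses the axis. We require the following.

\smallskip\noindent{\bf (D1):} No point lies on three sheets. Two sheets meet in finitely many arcs and points, called {\bf contacts}. The union $G$ of the sheets is connected.

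\smallskip\noindent{\bf (D2):} The union of the cells does not separate $\HH$.

\smallskip\noindent{\bf (D3):} $G$ is a stable network, the edges that run to the axis being regarded as pendant edges. The counterclockwise rotation is $2\pi$ around each ring, and $(2-m)\pi$ around each free liquid face with $m$ sides.

\smallskip
Here the sides of a liquid face are the edges of its boundary, and they are separated by ends of contacts, called {\bf cusps}. Note that an edge or contact lying between two faces that both reach the axis disconnects $G$. The complement of $D$ is one such face.

\begin{theorem}\label{no rings}
A diagram has no rings.
\end{theorem}

\begin{proof}
Take a diagram with the least positive number of rings. An edge that is a loop would be the whole boundary of a ring, which Lemma \ref{operations}(i) excludes. So all edges have rotation less than $\pi$ in absolute value.

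\step{one} We choose a leaf. Let $B_0$ be the union of the axis and the cells meeting it. Form the graph whose vertices are $B_0$ and the rings, with one edge for each contact between two of them. By (D2) it is a forest. Complete it to a tree by drawing auxiliary arcs through liquid faces; these arcs are not added to $G$.

Some ring $C$ is a leaf of this tree. The union $Z$ of the axis, the other cells and the auxiliary arcs is connected. It meets $\pa C$ in a single arc or point, which we call the joint.

Consider two contacts of $C$ with the outer sheet that are consecutive along $\pa C$ minus the joint. The arc of $\pa C$ between them divides $D$ in two. One part contains $Z$, and hence $C$. The other is therefore a free liquid face with two sides. By (D3) these sides have the same rotation, and we merge them by Lemma \ref{operations}(ii). We may thus assume that $C$ has at most one contact with the outer sheet.

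If $C$ has no such contact, or if the joint is the end of an auxiliary arc, then $\Gamma=\pa C$ is attached to the rest of $G$ in at most two points. This contradicts Lemma \ref{removal}(i). So $C$ has exactly one contact $xx'$ with the outer sheet, and one contact $yy'$ with another cell $C'$. We label them so that $y,x,x',y'$ is the clockwise order.

\step{two} We construct the gates. Suppose that the liquid face along the edge $yx$ is free, with $m$ sides. Its counterclockwise boundary runs along a side on $\pa C'$ to $y$, then to $x$, and then along a side on the outer sheet. In particular $m\ge3$. If $m=3$, let $p$ be the third cusp.

If $m\ge4$, move one point backwards from $y$ along the preceding side, and another forwards from $x$ along the following side, at proportional speeds. The rotation between them is initially greater than $-\pi$. When they reach the ends of their sides, it is less than
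\[
(2-m)\pi+(m-3)\pi=-\pi.
\]
So it equals $-\pi$ for a pair of interior points. We identify them to a point $p$ by Lemma \ref{operations}(ii), pushing the outer sheet across the face. This cuts off a triangle $pyx$ with rotation $-\pi$, and leaves a face with $m-1$ sides and rotation $(3-m)\pi$. We still have a diagram. If the face along $x'y'$ is free, we construct $p'$ in the same way.

Suppose that one of the two faces is not free, say that along $yx$. Then its side on the outer sheet starting at $x$ disconnects $G$. By Lemma \ref{operations}(iii) we may discard that side and everything beyond it, and $y$ becomes a gate lying on $\Gamma$. The other gate is $p'$, or is $y'$ by the same argument. This contradicts Lemma \ref{removal}(i). So both faces are free, and we are in the situation of Figure \ref{fig}.

\step{three} By Lemma \ref{removal}(ii) we may replace $\Gamma$ and its legs by a single edge. In the plane, this deletes $C$ and the two triangles, and creates a contact between $C'$ and the outer sheet. The rotations around $C'$ and around the remaining faces are unchanged. We obtain a diagram with one ring fewer.

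By minimality this diagram has no rings, so $C'$ meets the axis. The new edge then disconnects $G$, and has slope zero by Lemma \ref{operations}(iii). This contradicts Lemma \ref{removal}(ii).
\end{proof}

\section{Structure of rotationally symmetric minimizers}\label{sec:symmetric}

\begin{theorem}\label{symmetric}
Let $\lambda\le\lambda_c$. Every rotationally symmetric $\E\in\M_\lambda$ is a standard wet double bubble with liquid pressure $\lambda$.
\end{theorem}

\begin{proof}
Since $0<|L|<\e_c$, and the three volumes can be varied independently, we have $\lambda_L=\lambda$. Put $k_i=(\lambda_i-\lambda)/n$ for $i=0,1,2$.

\step{one} We show that the meridian section is a finite graph. A tangent cone to an air chamber at a point off the axis is the product of $\R^{n-1}$ and a planar minimizing cone, so it is a half-space. A tangent cone at a point of the axis is rotationally symmetric and minimizing. Since $\{z=c\rho\}$ is minimal only for $c=0$, it too is a half-space. So all boundary points of the air chambers are regular. By Theorem \ref{known}, each $\pa E_i$ is a compact embedded $C^{1,1}$ hypersurface, and no point lies on all three.

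Consider a point of type (b) off the axis. Write the two meridian curves as graphs over their common tangent line, and let $w\ge0$ be the gap between them. By \eqref{pressure inequality}, $w''>0$ on $\{w>0\}$ near the point. So $w$ is convex there, and its zero set is an interval or a point.

At a point of type (b) on the axis, the gap is radial and is a subsolution of an elliptic equation where it is positive. By the maximum principle, its zero set is locally a disk or a point.

It follows that the section $G\subset\HH$ of $\bigcup_i\pa E_i$ is a finite graph with smooth edges. The edges are {\bf films}, with multiplicity $\mu=2$, and {\bf wet arcs}, with multiplicity $\mu=1$. All edges at a vertex are tangent to each other.

\step{two} We compute the second variation. Let $X$ be a smooth vector field and $f_i=X\cdot\nu_i$. Along the flow of $X$, the second derivative of $\ps-\lambda_1|E_1|-\lambda_2|E_2|-\lambda|L|$ is
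\[
\sum_{i=0}^2\int_{\pa E_i}|\nabla f_i|^2-|A|^2f_i^2+(H_i-nk_i)\big(f_i\Div X-\Div^{\pa E_i}(f_iX^\top)\big).
\]
Here $A$ is the second fundamental form and $H_i$ is the mean curvature. This is the usual formula \cite[Theorem 3.1]{AFM}, which extends to $C^{1,1}$ boundaries by approximation in $C^1\cap W^{2,2}$.

The factor $H_i-nk_i$ vanishes on wet arcs. On a film it has the same value for both adjacent chambers, while the last bracket has opposite values. So the last terms cancel. By minimality and volume-fixing variations,
\begin{equation}\label{stability}
\sum_{i=0}^2\int_{\pa E_i}|\nabla f_i|^2-|A|^2f_i^2\ge0
\qquad\text{whenever}\quad\int_{\pa E_1}f_1=\int_{\pa E_2}f_2=0.
\end{equation}

This extends to normal displacements $\phi\,Y(\omega)\,\nu$ of the following kind. Here $\omega\in\mathbb S^{n-1}$ is the angular variable, $Y$ is smooth, and $\phi\nu$ is a continuous normal field on $G$ which is Lipschitz on edges and is $O(\rho)$ at the axis. Indeed, subtract the normal part of a smooth field that agrees with the displacement over the vertices. The remainder is an $H^1$-limit of smooth functions supported inside the smooth interfaces. The constraints are then restored by small corrections.

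Taking $Y=\omega_1$, for which the constraints hold automatically, we get
\begin{equation}\label{mode one}
Q(\phi):=\int_G\Big(\phi'^2+\Big(\frac{n-1}{\rho^2}-|A|^2\Big)\phi^2\Big)\mu\rho^{n-1}\,ds\ge0.
\end{equation}
Taking $Y=1$, we get
\[
Q(\phi)\ge(n-1)\int_G\phi^2\mu\rho^{n-3}\,ds
\]
for all $\phi$ that satisfy the two constraints in \eqref{stability}. Therefore
\begin{equation}\label{nullity}
\dim\{\phi:Q(\phi)=0\}\le2.
\end{equation}

\step{three} We turn $G$ into a network. Orient an edge by its unit tangent $\tau=(\tau_z,\tau_\rho)$, and let $\nu=(-\tau_\rho,\tau_z)$. The translations orthogonal to the axis and the rotations tilting the axis show that both components of
\[
J=(\nu_\rho,\ z\nu_\rho-\rho\nu_z)=\frac{d}{ds}\,T(z,\rho),\qquad T(z,\rho)=\Big(z,\frac{z^2+\rho^2}2\Big),
\]
solve the Euler--Lagrange equation of \eqref{mode one} on each edge.

At the end of a film, the mean curvature of the film is the average of those of the two wet arcs, all taken with respect to the same normal. The same is then true of the meridian curvatures, and hence of $J'$. So the outgoing derivatives of $J$, weighted by $\mu$, sum to zero there. This also holds at an isolated contact, where each of the two curves has continuous curvature.

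The map $T$ is an orientation-preserving diffeomorphism of $\HH$ onto its image. So we may write $J=R(\cos\alpha,\sin\alpha)$ with $R>0$, and $\alpha\in\R/\pi\Z$ is the direction of the tangent line to $T(G)$. Put $\phi=R\psi$ and $dt=ds/(\mu\rho^{n-1}R^2)$, and let a dot denote $d/dt$. The Wronskian
\begin{equation}\label{slope}
\dot\alpha=\mu\rho^{n-1}\det(J,J')=\mu\rho^{n-1}(n\nu_\rho-H\rho)
\end{equation}
is constant on each edge, where $H$ is the mean curvature with respect to $\nu$. Its outgoing values sum to zero at each vertex. Integration by parts gives
\[
Q(\phi)=\int_G(\dot\psi^2-\dot\alpha^2\psi^2)\,dt.
\]
On an edge running to the axis, $\dot\alpha=0$ and $R=O(\rho)$. We take $\psi$ constant near the axis and truncate the edge there. Thus $G$ is a stable network.

On each component of $G$ the waves are null vectors of $Q$. They span a two-dimensional space unless $\alpha$ is constant, in which case the component is the section of a round sphere. Since there are four chambers of positive volume, $G$ cannot consist of only one or two such spheres. Hence
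\begin{equation}\label{lower nullity}
\dim\{\phi:Q(\phi)=0\}\ge2,\quad\text{with equality only if $G$ is connected.}
\end{equation}
By \eqref{nullity}, $G$ is connected. In particular every film has an end off the axis, so \eqref{pressure inequality} gives $k_i+k_j>0$ whenever $E_i$ and $E_j$ have a contact.

\step{four} We show that $E_0$ has no bounded component. Suppose that $C$ is one. If $\lambda\ge0$, then $\pa C$ has mean curvature at most $nk_0=-\lambda\le0$ on every edge. This is impossible at the point of $\pa C$ farthest from a given point of the axis.

If $\lambda<0$, let $\Psi(v_1,v_2)$ be the value of \eqref{pressure problem}, in which the bound on $|L|$ can be dropped. We claim that
\begin{equation}\label{monotone}
\Psi\text{ is strictly increasing in each variable.}
\end{equation}
The function $\Psi$ is continuous, by the scaling argument used for $\varphi_\e$, and it tends to infinity with either volume. If \eqref{monotone} failed for the first variable, $\Psi(\cdot,v_2)$ would have a local minimum at some $w>0$. By Lemma \ref{symmetry} there is a rotationally symmetric minimizer with volumes $w,v_2$. For this minimizer $\lambda_1=0$, and \eqref{stability} holds without the constraint on $E_1$. Step two then bounds its nullity by one, contradicting \eqref{lower nullity}. The second variable is treated in the same way.

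Moving $C$ from $E_0$ to $E_1$ does not increase the energy, and it increases $|E_1|$. This contradicts \eqref{monotone}.

\step{five} We show that the complement of $\overline{E_1\cup E_2}$ is connected. By step four, a bounded component $W$ of it consists of liquid. Exchanging the names of the bubbles if necessary, assume that $\pa W$ has at least as much area on $\pa E_1$ as on $\pa E_2$. Then $P(E_1\cup W)\le P(E_1)$.

Intersect $E_1\cup W$ with a half-space so that its volume is $v_1$ again, and give the removed part to the liquid. This strictly lowers the perimeter of the first bubble. It leaves $E_0$, $E_2$ and all volumes unchanged, which contradicts minimality.

\step{six} We obtain a diagram. Since $G$ is connected, the section of each component of an air chamber is bounded by a single curve. The curve bounding $E_0$ reaches the axis. Otherwise the divergence-free field $\rho^{1-n}\nabla\rho$ would be smooth near the cluster and would preserve all volumes. Its tangential divergence is $(n-1)\rho^{-n}\tau_z^2$, so the first variation of $\ps$ would be positive.

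Let $D$ be the closed section of $E_1\cup E_2\cup L$, and let the cells be the closed sections of the components of $E_1$ and $E_2$. Conditions (D1) and (D2) have been proved. The rotation numbers in (D3) are given by the theorem of turning tangents for $T(G)$, since each cusp of a liquid face has exterior angle $\pi$. By Theorem \ref{no rings}, every component of each air chamber meets the axis.

\step{seven} We conclude. Every contact now disconnects $G$, so the total slope passing through it is zero by Lemma \ref{operations}(iii). By \eqref{slope}, on a contact between $E_i$ and $E_j$ we have
\[
\nu_i\cdot\nabla\rho=\frac{k_i-k_j}{2}\,\rho.
\]
In particular the films are spherical or flat. On a wet arc of $\pa E_i$ ending at such a contact, \eqref{slope} gives
\[
\nu_i\cdot\nabla\rho=k_i\rho-F\rho^{1-n},\qquad \dot\alpha=-nF.
\]
Evaluating at the cusp, we find $F=\frac12(k_i+k_j)\rho^n>0$.

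Since $G$ is connected, every wet arc ends at a contact. So every wet arc has nonzero slope and cannot disconnect $G$. It follows that all liquid faces are free. No contact has both ends on the same liquid face, since one of the adjacent air faces would then be cut off from the axis.

The boundary of a liquid face is thus a simple cycle, attached to the rest of $G$ at points that disconnect $G$. By Lemma \ref{operations}(iii) it is itself a stable network. Its slope is therefore a constant $-nF<0$, and its rotation is $(2-m)\pi$. Lemma \ref{operations}(i) forces $m=3$.

Suppose there were two liquid faces. A point $q$ on a contact would separate their boundaries. The function equal to $\sin(\alpha-\alpha(q))$ on one side of $q$, and to $0$ on the other, would be a null vector of $Q$ that is not a wave. This contradicts \eqref{nullity}.

So there is exactly one liquid face. It is a triangle, and the films starting at its three cusps run to the axis. There are exactly three sheets, one for each air chamber. This is Definition \ref{standard}, with $-nk_0=\lambda$.
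\end{proof}

\section{Classification of minimizers}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{known} and Lemma \ref{contact set}, it remains to show that every $\E\in\M_\lambda$ is standard. We prove, by downward induction on $j$, that this holds if $\E$ is symmetric about $j$ mutually orthogonal hyperplanes. The case $j=n$ follows from Lemma \ref{symmetry} and Theorem \ref{symmetric}. The case $j=0$ is the theorem.

Let $j<n$. Lemma \ref{bisection} gives a hyperplane $M$, orthogonal to the given ones, such that $\E^\pm\in\M_\lambda$. By induction both $\E^\pm$ are standard. A hyperplane of symmetry of a standard wet double bubble preserves the cap $\pa E_0\cap\pa E_1$ and each of its sides, so it contains the axis. Thus both axes lie in $M$.

Since $\h(M\cap\pa^*E_i)=0$, the traces of $E_i$ on the two sides of $M$ agree. So $\E^+$ and $\E^-$ have the same section by $M$. This section determines the axis, as the axis within $M$ of the section of the cap, and therefore determines the cluster. Hence $\E^+=\E^-=\E$.
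\end{proof}

\begin{proof}[Proof of Theorem \ref{volume}(i)]
The convex envelope has a supporting line at $\e$, of slope $\lambda$ say. Then $\e\in\I_\lambda$, so $\lambda\le\lambda_c$ and every minimizer of \eqref{volume problem} belongs to $\M_\lambda$.
\end{proof}

\section{Uniqueness near the dry double bubble}\label{sec:dry}

\begin{proof}[Proof of Theorem \ref{volume}(ii)]
We show that $\M_\lambda$ consists of a single cluster, up to isometries, when $-\lambda$ is large. This suffices. The liquid volume $\e(\lambda)>0$ is then single valued and has closed graph, so it is continuous. It tends to zero as $\lambda\to-\infty$, because $|\lambda|\e(\lambda)\le\varphi_0$. Its range therefore contains an interval $(0,\e_0)$. Moreover, every minimizer of \eqref{volume problem} at $\e(\lambda)$ lies in $\M_\lambda$.

\step{one} We prove convergence. Let $\lambda<0$ and $\E\in\M_\lambda$, placed so that $E_1$ lies above $E_2$ on the axis. By \eqref{monotone} we have $\lambda_1,\lambda_2\ge0$, that is, $k_i\ge k_0=-\lambda/n$. The sides of the liquid triangle have curvature
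\[
\kappa_i=k_i+(n-1)F\rho^{-n}\ge k_0,
\]
and they turn through $\pi$ in total. So the triangle has perimeter at most $\pi/k_0$. Also $\ps(\E)\le\varphi_0$.

As $\lambda\to-\infty$, the three caps therefore converge, up to translations and subsequences, to three possibly degenerate caps with a common rim. These enclose the volumes $v_1,v_2$ with energy at most $\varphi_0$. By \cite{HMRR,Rei} they form the dry double bubble.

\step{two} We apply the implicit function theorem. Set
\[
t=1/k_0,\qquad \delta_i=(k_i-k_0)/2,\qquad a^n=tF.
\]
Let $\nu_{ij}=-\nu_{ji}$ be the outer normal of $E_i$, in the meridian plane, at its cusp with $E_j$. By \eqref{standard equations},
\begin{equation}\label{cusps}
(\nu_{ij})_\rho=(\delta_i-\delta_j)\,a\,\big(1+t(\delta_i+\delta_j)\big)^{-1/n},\qquad (i,j)=(0,1),(1,2),(2,0).
\end{equation}
Parametrize the $i$th side of the triangle by the angle $\beta$ of its normal $\nu_i=(\cos\beta,\sin\beta)$. Then
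\[
t\sin\beta=(1+2t\delta_i)\rho-a^n\rho^{1-n}.
\]
So $\rho$ and $t\kappa_i$ are smooth functions of $\beta,a,\delta_i,t$ up to $t=0$, where they equal $a$ and $n$. The condition that the triangle closes in the $z$-direction is
\begin{equation}\label{closing}
\sum_{i=0}^2\int_{\text{side }i}\frac{\sin\beta}{t\kappa_i}\,d\beta=0.
\end{equation}

The six unknowns $a,\delta_1,\delta_2,\nu_{01},\nu_{12},\nu_{20}$ determine the cluster. They satisfy the six equations \eqref{cusps}, \eqref{closing}, $|E_1|=v_1$ and $|E_2|=v_2$, all of which are smooth up to $t=0$. By step one, the unknowns converge to their dry values. It remains to check that the system is nondegenerate there.

At $t=0$, two of the equations \eqref{cusps} determine $\delta_1$ and $\delta_2$. Their sum with the third, together with \eqref{closing}, says that $\nu_{01}+\nu_{12}+\nu_{20}=0$. The linearization of this equation allows only a common rotation of the three normals. We are left with the family of dry double bubbles, with rim radius $a$ and cap angles $2\pi/3-\vartheta$, $\vartheta$ and $2\pi/3+\vartheta$, where $|\vartheta|<\pi/3$. Their volumes are
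\[
a^{n+1}\big(c(2\pi/3-\vartheta)+c(\vartheta)\big),\qquad a^{n+1}\big(c(2\pi/3+\vartheta)-c(\vartheta)\big),
\]
where $c(\theta)$ is the signed volume under a cap with unit rim radius and contact angle $\theta$.

The function $c'$ is even and is strictly increasing on $[0,\pi)$. Indeed, for $\theta\le\pi/2$, the $\theta$-derivative of the height of the cap at radius $s$ is
\[
\frac{1-s^2}{q(q+\cos\theta)},\qquad q=(1-s^2\sin^2\theta)^{1/2},
\]
which increases with $\theta$. For $\theta\ge\pi/2$, the number $c'(\theta)$ is a constant multiple of
\[
(\sin\theta)^{-n-2}\int_0^\theta(\cos\gamma-\cos\theta)\sin^{n-1}\gamma\,d\gamma,
\]
and both factors increase.

Since $|\vartheta|<2\pi/3\pm\vartheta$, the first volume has negative $\vartheta$-derivative and the second has positive $\vartheta$-derivative. Both have positive $a$-derivative. The Jacobian is therefore nonzero, and the solution near the dry one is unique for all small $t$.
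\end{proof}

\begin{thebibliography}{HMRR02}

\bibitem[AFM13]{AFM} E. Acerbi, N. Fusco and M. Morini, \emph{Minimality via second variation for a nonlocal isoperimetric problem}, Comm. Math. Phys. 322 (2013), 515--557.

\bibitem[BM98]{BM} K. Brakke and F. Morgan, \emph{Instability of the wet X soap film}, J. Geom. Anal. 8 (1998), 749--767.

\bibitem[DB13]{DB} F. D\"orfler and F. Bullo, \emph{Kron reduction of graphs with applications to electrical networks}, IEEE Trans. Circuits Syst. I 60 (2013), 150--163.

\bibitem[HMRR02]{HMRR} M. Hutchings, F. Morgan, M. Ritor\'e and A. Ros, \emph{Proof of the double bubble conjecture}, Ann. of Math. 155 (2002), 459--489.

\bibitem[Hut97]{Hut} M. Hutchings, \emph{The structure of area-minimizing double bubbles}, J. Geom. Anal. 7 (1997), 285--304.

\bibitem[KMS22]{KMS} D. King, F. Maggi and S. Stuvard, \emph{Plateau's problem as a singular limit of capillarity problems}, Comm. Pure Appl. Math. 75 (2022).

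\bibitem[Law14]{Law} G. Lawlor, \emph{Double bubbles for immiscible fluids in $\R^n$}, J. Geom. Anal. 24 (2014), 190--204.

\bibitem[Mag12]{Mag} F. Maggi, \emph{Sets of finite perimeter and geometric variational problems}, Cambridge University Press, 2012.

\bibitem[MN25]{MN} E. Milman and J. Neeman, \emph{The structure of isoperimetric bubbles on $\R^n$ and $\mathbb S^n$}, Acta Math. 234 (2025).

\bibitem[MNR26]{MNR} F. Maggi, M. Novack and D. Restrepo, \emph{Wetting theorems in capillarity theory}, arXiv:2610.19116.

\bibitem[Nov23]{Nov} M. Novack, \emph{Regularity for minimizers of a planar partitioning problem with cusps}, preprint, 2023.

\bibitem[Rei08]{Rei} B. W. Reichardt, \emph{Proof of the double bubble conjecture in $\R^n$}, J. Geom. Anal. 18 (2008), 172--191.

\bibitem[Sul26]{Sul} \emph{Sullivan's multi-bubble isoperimetric conjecture and its spherical analogue}, arXiv:2612.10723. See also arXiv:2612.11573 and arXiv:2612.13811.

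\bibitem[Wan26]{Wang} Z. Wang, \emph{Noncritical multi-bubbles and hyperbolic double bubbles}, arXiv:2611.00252.

\bibitem[Wel26]{Wel} J. Wellington, \emph{Isoperimetric clusters with a liquid phase}, arXiv:2609.32145.

\bibitem[WH99]{WH} D. Weaire and S. Hutzler, \emph{The physics of foams}, Oxford University Press, 1999.

\end{thebibliography}

\end{document}
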